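# The edge of Dyson Brownian motion with arbitrary initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest particles of β-Dyson Brownian motion for every β > 0, every finite initial configuration and every time. We find the scale on which the top particle fluctuates around the free-convolution edge, and prove an upper tail bound $Ce^{-\beta x^{3/2}/3}$ on that scale. We show that the law of the rescaled edge is a Hölder continuous function of a parameter in a compact set, which describes all possible edge limits. The limit is the Airy$_\beta$ process if and only if a Lindeberg-type condition holds. Under the hypothesis of Aggarwal and Huang, their rigidity bound $(\log n)^{15}n^{-2/3}$ improves to the optimal $C(\log n)^{4/3}n^{-2/3}$.

## 1. Introduction

Fix $\beta>0$ and put $\theta=\beta/2$, $\nu=\sqrt{2/\beta}$. Unless stated otherwise, constants $C,c>0$ depend only on $\beta$. Dyson Brownian motion started from $a_1\ge\dots\ge a_n$ is the ordered solution of
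$$d\lambda_i=\nu\,dB_i+\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j},\qquad \lambda_i(0)=a_i.\tag{1}$$
Put
$$G(w)=\sum_i\frac1{w-a_i},\qquad E_t=\min_{w>a_1}\big(w+tG(w)\big).$$
The usual macroscopic time is $\mathsf t=nt$. The number $E_t$ is the right edge of the free convolution of $n^{-1}\sum\delta_{a_i}$ with the semicircle law of variance $\mathsf t$.

### Known results

Aggarwal and Huang [AH], improving on [LY, AdH], assume $\beta\ge1$ and
$$a_1\le0,\qquad \#\{i:a_i\ge-x\}\ge \mathsf b\,n\,x^{3/2}\quad\text{for }\eta_*\le x\le\mathsf T^2,\tag{2}$$
with constants $\mathsf b\in(0,1)$ and $\mathsf T\ge100$. They prove that, with probability $1-C(\mathsf b,\mathsf T)e^{-(\log n)^2}$,
$$\lambda_1(t)\le E_t+(\log n)^{15}n^{-2/3}\quad\text{for all }\mathsf t\in[2^{60}\mathsf b^{-6}\sqrt{\eta_*},\mathsf T].$$
They obtain Tracy–Widom fluctuations if, in addition, $\mathsf t\ge n^{-1/3+\varepsilon}$ and the free convolution obeys two-sided square-root bounds.

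Huang and Xu [HX] have since treated arbitrary bounded data for $\beta\ge1$, at macroscopic precision. Huang, Xu and Xu [HXX] proved convergence to the Airy$_\beta$ line ensemble for all $\beta>0$, at a fixed macroscopic time at which the limiting density has a regular square-root edge. These two papers also cover interior gaps and other models, respectively, which we do not consider.

More is known in special cases:

- For $a=0$ there are sharp tail bounds [LR, Ba].
- For $\beta=2$ there are determinantal results for large classes of data [CP, Ra], and limit ensembles with infinitely many parameters [Di].
- For finite-rank perturbations, see [BBP, BV, LS].

### New results

Let $\xi>a_1$ be the minimiser defining $E_t$, so that $\sum_i(\xi-a_i)^{-2}=1/t$. Define
$$\sigma_t=t\Big(\sum_i(\xi-a_i)^{-3}\Big)^{1/3},\qquad q_i=\frac{t}{\sigma_t(\xi-a_i)},\qquad \hat\lambda_i=\frac{\lambda_i(t)-E_t}{\sigma_t}.$$
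For $i>n$ set $q_i=0$ and $\hat\lambda_i=-\infty$. The set
$$\mathcal Q=\Big\{q_1\ge q_2\ge\dots\ge0:\ \sum q_i^3\le1\Big\}$$
is compact in the sup norm. The sequences above lie in the dense subset $\mathcal Q_0$ of finitely supported sequences with $\sum q_i^3=1$. Put
$$h_q(u)=u^2-\sum_i\frac{q_i^4u^3}{1+q_iu},\qquad I_q(x)=\int_{-1/q_1}^\infty\big(x-h_q(u)\big)_+\,du .$$

**Theorem 1 (rigidity).** The following hold for all $n$, $a$, $t>0$ and $x>0$.

(a) We have
$$\mathbb P(\hat\lambda_1\ge x)\le C\,(2+I_q(x))^{(1-\theta)_+}e^{-\theta I_q(x)},$$
with $C=1$ if $\beta\ge2$. Moreover,
$$I_q(x)\ge\tfrac23x^{3/2}\Big(1+\sqrt{(1-q_1\sqrt x)_+}\Big)\qquad\text{and}\qquad\mathbb P(\hat\lambda_1\ge x)\le C'e^{-\beta x^{3/2}/3},$$
where $C'$ depends only on $\beta$.

(b) We have $\mathbb P(\hat\lambda_1\le-x)\le Ce^{-cx^{1/15}}$ and $\mathbb P(\hat\lambda_1\ge x)\ge c(\beta,x)>0$.

Thus $\sigma_t$ is always the true order of $\lambda_1(t)-E_t$. In particular, $n^{2/3}(\lambda_1(t)-E_t)$ is tight exactly when $n^{2/3}\sigma_t$ is bounded. This answers the question posed in the preface of [AH], of when optimal edge rigidity holds. For $1\ll x\ll q_1^{-2}$, part (a) gives the sharp Tracy–Widom exponent $\frac{2\beta}3x^{3/2}$.

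Call $X=(X_i(s))_{i\ge1,s\le0}$ an *ensemble* if its curves are continuous, ordered, $[-\infty,\infty)$-valued, and tend to $-\infty$ locally uniformly as $i\to\infty$. Let $d(X,\tilde X)$ be the infimum of those $\delta\in(0,1]$ for which
$$\big|X_i(s)\vee(-\delta^{-1})-\tilde X_i(s)\vee(-\delta^{-1})\big|\le\delta\quad\text{for all $i$ and }s\in[-\delta^{-1},0],$$
with $\inf\emptyset=1$. This metric is complete and separable. Write $\mathcal A$ for the Airy$_\beta$ line ensemble.

**Theorem 2 (all edge limits).** There are random ensembles $X^q$, $q\in\mathcal Q$, on one probability space such that
$$\mathbb E\,d(X^q,X^{\tilde q})\le C\|q-\tilde q\|_\infty^{c},$$
and $(\hat\lambda_i)_i$ has the law of $X^q(0)$ for every $(n,a,t)$. The ensemble $X^0$ has the law of $(\mathcal A_i(s)-s^2/4)$.

Hence the possible limit laws of $(\hat\lambda_i)_i$ are exactly the laws of $X^q(0)$, $q\in\mathcal Q$. Also, the Lévy distance from $\hat\lambda_1$ to the Tracy–Widom law $TW_\beta$ is at most $Cq_1^c$.

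**Theorem 3 (criterion for universality).** For any sequence of triples $(n,a,t)$, the following are equivalent.

1. $q_1\to0$, that is, $\sum_i\big(\frac{\xi-a_1}{\xi-a_i}\big)^3\to\infty$.
2. $(\hat\lambda_i)_i$ converges in finite-dimensional distributions to the Airy$_\beta$ point process.
3. The curves $s\mapsto\sigma_t^{-1}\big(\lambda_i(t+s\sigma_t^2)-E_{t+s\sigma_t^2}\big)$ converge jointly in law to $\mathcal A$, locally uniformly on $\mathbb R$.

**Corollary 4.** Assume (2), and let $\beta>0$ and $\bar\sigma=(4/(\mathsf bn))^{2/3}$. For $\mathsf t\in[4\mathsf b^{-1}\sqrt{\eta_*},\mathsf T]$ we have $\sigma_t\le\bar\sigma$ and $q_1\le8\mathsf b^{-4/3}/(n^{1/3}\mathsf t)$. For all $x>0$,
$$\mathbb P\big(\lambda_1(t)\ge E_t+(x+1)\bar\sigma\text{ for some such }\mathsf t\big)\le C\sqrt{\mathsf T}\,n^{2/3}e^{-\beta x^{3/2}/3}.$$

So $(\log n)^{15}$ in [AH] can be replaced by $C(\beta,\mathsf b)(\log n)^{4/3}$ with the same probability. The power $4/3$ is optimal, by the tail lower bound of [LR] for $a=0$ and $\beta\ge1$. Universality holds in this time range whenever $n^{1/3}\mathsf t\to\infty$, with no square-root hypothesis.

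We have not optimised the Hölder exponent or the lower-tail exponent. The necessity in Theorem 3 is proved for the joint law of the particles, not for $\hat\lambda_1$ alone.

### Method and credit

Theorem 1(a) compares two tilts by rank-one spherical integrals. Such tilts are used for large deviations in [GH, McK], and comparing two of them is inspired by [EJS].

For Theorem 2 we form a hybrid of two systems, with the nearby particles of one and the distant particles of the other. Two stability estimates keep the hybrid close to both. The method of characteristics follows [HL, AdH, AH], with random characteristics as in [vSW]. Coupling by common noise is used at the edge in [LY, La], and Lemma 8 uses a form of Bourgade's observable [Bo]. For $\beta=2$, [AL] shows that distant particles act only through a translation and a space-time change.

## 2. Preliminaries

We use three results from the literature.

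- **Existence** [CL]. For all $\beta>0$ and all ordered initial data, (1) has a unique strong ordered solution. Each $(\lambda_i-\lambda_j)^{-1}$ is locally integrable in time.
- **Subordination** [Bi]. For $t>0$, the map $w\mapsto w+tG(w)$ has a holomorphic right inverse from the upper half-plane $\mathbb H$ into $\mathbb H$.
- **The Gaussian case** [La, GXZ, HZ, RRV]. Let $\mu$ be the stationary solution of (1) with added drift $-\mu_i/2$. Then $n^{1/6}\mu_i(sn^{-1/3})-2n^{2/3}$ converges in law, locally uniformly, to the stationary ensemble $\mathcal A$. The sequence $\mathcal A(0)$ is the Airy$_\beta$ point process, $\mathcal A_1(0)\sim TW_\beta$, and $\log\mathbb P(TW_\beta>x)\sim-\frac{2\beta}3x^{3/2}$.

We often use the *exponential inequality*. Suppose a continuous real or complex semimartingale has total drift (the variation of its finite-variation part) at most $D$ and bracket at most $V$. Then the probability that it ever moves more than $D+x$ from its starting value is at most $4e^{-x^2/(4V)}$.

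By translation and Brownian scaling we may assume $\xi=0$ and $\sigma_t=1$, and we do so except in the proof of Corollary 4. Writing $E=E_t$ and $h=h_q$, we have
$$a_i=-\frac t{q_i},\quad t=\sum q_i^2,\quad E=\sum q_i,\quad h(u)=\sum\frac{q_i^3u^2}{1+q_iu}=tu+tG(tu)-E.\tag{3}$$
In particular every $q\in\mathcal Q_0$ occurs. Absent particles are placed at $-\infty$.

**Lemma 5 (comparison; cf. [AH]).** Let $x$ and $y$ solve (1) with $n$ and $m\le n$ particles, the same noise, and the same added drift $b_t(\cdot)$, nonincreasing in space. Let each $x_i$ have a further nonnegative drift. If $y\le x$ initially, then $y\le x$ at all times.

*Proof.* The differences $u_i=y_i-x_i$, $i\le m$, are absolutely continuous. Dropping nonpositive terms gives, for almost every time,
$$\frac12\frac d{dt}\sum_i(u_i^+)^2\le-\sum_{i<j\le m}\frac{(u_i^+-u_j^+)(u_i-u_j)}{(x_i-x_j)(y_i-y_j)}\le0.\qquad\square$$

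## 3. The upper tail

**Proof of Theorem 1(a).** Put $y=E+x$.

*Step 1: a martingale.* Let $k_\alpha(r)=r^{\theta-1}e^{\alpha r}1_{r>0}/\Gamma(\theta)$ and $F_\lambda=k_{\lambda_1}*\dots*k_{\lambda_n}$. Up to a factor independent of $\lambda$, $F_\lambda(r)$ is the mean of $e^{r\sum w_i\lambda_i}$ over a Dirichlet$(\theta,\dots,\theta)$ vector $w$. So for $r>0$ it is smooth and positive, and $0\le\partial_{\lambda_i}\log F_\lambda(r)\le r$.

Its Laplace transform is $P_\lambda(w)=\prod(w-\lambda_i)^{-\theta}$ for $w>\lambda_1$. The generator $\mathcal L$ of (1) satisfies
$$\mathcal LP=\frac12\Big[\sum\frac1{(w-\lambda_i)^2}+\theta\Big(\sum\frac1{w-\lambda_i}\Big)^2\Big]P=\frac1\beta\,\partial_w^2P .$$
Hence $\mathcal LF_\lambda(r)=\beta^{-1}r^2F_\lambda(r)$.

It follows that $e^{-sr^2/\beta}F_{\lambda(s)}(r)/F_a(r)$ is a stochastic exponential with bounded integrand. By Girsanov's theorem, tilting by it adds the nonnegative drifts $\nu^2\partial_{\lambda_i}\log F$. With Lemma 5 this gives
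$$\mathbb EF_{\lambda(t)}(r)=e^{tr^2/\beta}F_a(r),\qquad \mathbb P(\lambda_1(t)\ge y)\,\mathbb EF_{\lambda(t)}(r)\le\mathbb E\big[F_{\lambda(t)}(r);\lambda_1(t)\ge y\big].\tag{4}$$

*Step 2: averaging in $r$.* Let $\varphi(w)=e^{-\theta(w-y)^2/(2t)}$. For a compact interval $J\subset(a_1,\infty)$ put
$$\chi_J(r)=\int_J\varphi(w+tr/\theta)\,dw,\qquad Z_J=\int_0^\infty\chi_J(r)e^{-ry}F_{\lambda(t)}(r)\,dr .$$
Since $\varphi(w+tr/\theta)e^{-ry+tr^2/\beta}=\varphi(w)e^{-rw}$, the identity in (4) gives
$$\mathbb EZ_J=\int_Je^{-\theta\Phi(w)}dw,\qquad\Phi(w)=\frac{(w-y)^2}{2t}+\sum\log(w-a_i).$$

*Step 3: moving the window.* For real $m\ge1$, put $C_m=1$ if $\theta\ge1$ and $C_m=\theta^{-1}(m+1)^{1-\theta}$ if $\theta<1$. For $b\ge0$ and an interval $K$ of length $\ell$, we claim
$$\int_Kk_b\le C_m\int_{K+m\ell}k_b.\tag{5}$$
For $\theta\ge1$ this holds because $k_b$ is nondecreasing. For $\theta<1$ we may assume $\sup K>0$. We may also assume $b=0$, because $K+m\ell$ lies to the right of $K$. With $g=\max(\sup K,\ell)$, the integral of $r^{\theta-1}1_{r>0}$ over $K$ is at most $\ell g^{\theta-1}/\theta$. Over $K+m\ell$ it is at least $\ell((m+1)g)^{\theta-1}$. This proves (5).

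The function $\chi_J$ is a positive mixture of indicators of intervals of length $\ell=\theta|J|/t$. For $J'=J-m|J|\subset(a_1,\infty)$ we have $\chi_{J'}(r)=\chi_J(r-m\ell)$. Also, $e^{-ry}F_\lambda(r)$ is the convolution of $k_{\lambda_1-y}$ with a positive measure. So (5) gives $Z_J\le C_mZ_{J'}$ on $\{\lambda_1(t)\ge y\}$. By (4),
$$\mathbb P(\lambda_1(t)\ge y)\le C_m\int_{J'}e^{-\theta\Phi}\Big/\int_Je^{-\theta\Phi}.\tag{6}$$

*Step 4: optimising.* By (3), $\frac d{du}\Phi(tu)=h(u)-x$. On $(-1/q_1,\infty)$ the function $h$ is convex and nonnegative, vanishes at $0$, and tends to infinity at both ends. Let $u_-<0<u_+$ solve $h=x$. Then $\Phi(tu_-)-\Phi(tu_+)=I:=I_q(x)$.

Take $J'$ and $J$ to be the leftmost and rightmost subintervals of $[tu_-,tu_+]$ of relative length $1/(m+1)$. If $\theta\ge1$, letting $m\to\infty$ in (6) gives the bound $e^{-\theta I}$.

If $\theta<1$, take $m=1+I$. Convexity gives $x(u_+-u_-)\le2I$, so $\Phi$ varies by at most $2$ on each of $J$ and $J'$. Then (6) is at most $C(2+I)^{1-\theta}e^{-\theta I}$.

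Finally, $h(u)\le u^2$ for $u\ge0$. If $q_1\sqrt x<1$, then $h(u)\le u^2/(1-q_1\sqrt x)$ on $[-\sqrt x,0]$. Integrating gives the stated lower bound on $I$. Since $h\le1/2$ on $[-1/2,0]$, we also have $I\ge\frac23x^{3/2}+\frac x2-\frac14$. The term $x/2$ absorbs the polynomial factor, which gives the last bound. $\square$

**Proof of Corollary 4.** Let $y=(\mathsf b\mathsf t/4)^2\in[\eta_*,\mathsf T^2]$. If $\xi<y$, then (2) gives $n/\mathsf t>\mathsf bny^{3/2}/(2y)^2=n/\mathsf t$, which is absurd. So $\xi\ge y$, and therefore
$$\sigma_t^3\le t^2/y=\bar\sigma^3,\qquad q_1^{-3}\ge\tfrac18\#\{i:a_i\ge-y\}\ge\tfrac18\mathsf bny^{3/2}.$$

The function $E_t$ is continuous and increasing, with $a_1\le E_t\le a_1+2\sqrt{\mathsf T}$. Split the time range into at most $1+2\sqrt{\mathsf T}/\bar\sigma$ intervals, on each of which $E_t$ grows by at most $\bar\sigma$.

Suppose $\lambda_1-E$ reaches $(x+1)\bar\sigma$ in one of them. Since $\lambda_1$ has nonnegative drift, with conditional probability at least $1/2$ we have $\lambda_1-E\ge x\bar\sigma$ at its right endpoint. Apply Theorem 1(a) at the endpoints and sum. $\square$

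## 4. The edge process and its characteristics

Let $W_i$ be independent two-sided Brownian motions, and let $\mathcal F_s$ be generated by their increments up to time $s$. For $q\in\mathcal Q_0$, take the data (3). For $s\le0$ put $\vartheta(s)=t^2/(t-s)$, and drive (1) by the Brownian motions $B_i(\vartheta(s))=\int_{-\infty}^s\frac t{t-s'}dW_i(s')$. Define
$$X_i^q(s)=\frac{t-s}t\,\lambda_i(\vartheta(s))-E.\tag{7}$$
Then $X^q(0)=\hat\lambda$, and
$$dX_i=\nu\,dW_i+\sum_{j\ne i}\frac{ds}{X_i-X_j}-\gamma_s(X_i+E)\,ds,\qquad\gamma_s=\frac1{t-s}.\tag{8}$$

A *system* is a solution of (8) with finitely many particles and any constants $t>0$, $E\in\mathbb R$. By the time change (7), systems exist from any configuration at any finite starting time. The *field* of a system is
$$\mathcal G_s(z)=\sum_i\frac1{z-X_i(s)}-\gamma_s(z+E).$$

Let $z_s$ be an adapted $C^1$ path avoiding the particles. Put
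$$r_i=(z_s-X_i)^{-1},\qquad p=\mathcal G_s(z_s),\qquad S=-\mathcal G_s'(z_s)=\gamma_s+\sum r_i^2 .$$
Itô's formula and the identity $(X_i-X_j)^{-1}=r_j+r_j^2/(r_i-r_j)$ give
$$dr_i=\nu r_i^2dW_i+\Big[(\nu^2-1)r_i^3+\gamma r_i+\sum_{j\ne i}\frac{r_i^2r_j^2}{r_i-r_j}+r_i^2(p-\dot z)\Big]ds .$$
Summing over $i$ and using $\dot\gamma=\gamma^2$, we get
$$dp=\nu\sum r_i^2\,dW_i+\Big[(\nu^2-1)\sum r_i^3+S(p-\dot z)\Big]ds.\tag{9}$$

A *characteristic* is a path with $\dot z=p$. Along a characteristic,
$$dr_i=\nu r_i^2dW_i+\Big[(\nu^2-2)r_i^3+Sr_i+\sum_{j\ne i}\frac{r_ir_j^3}{r_i-r_j}\Big]ds,\tag{10}$$
$$dS=2\nu\sum r_i^3\,dW_i+\Big[S^2+3(\nu^2-1)\sum r_i^4\Big]ds.\tag{11}$$
These equations do not involve $t$ or $E$. Absent particles have $r_i=0$ and contribute nothing.

For $X^q$, and for $u>0$ or $u\in\mathbb H$, let $g$ solve $\dot g=\sum(g-\lambda_i)^{-1}$ with $g(0)=tu$. Then $z_s=\frac{t-s}tg(\vartheta(s))-E$ is a characteristic, which we say has *label* $u$. Put
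$$\Lambda_s=(t-s)\exp\Big(-\int_0^{\vartheta(s)}\sum_i(g-\lambda_i)^{-2}\Big),\qquad\Pi=S\Lambda,\qquad Q_i=\Lambda r_i ,$$
so that $\dot\Lambda=-S\Lambda$. We have
$$p=\frac t{t-s}\dot g-\frac gt,\qquad S=\frac1{t-s}+\frac{t^2}{(t-s)^2}\sum(g-\lambda_i)^{-2}.$$
Hence, by (3), as $s\to-\infty$,
$$p\to-u,\quad z-sp\to h(u),\quad\Pi\to1,\quad\Lambda+s\Pi\to h'(u),\quad Q_i\to\frac{q_i}{1+q_iu}.\tag{12}$$

Equations (9) and (11) give
$$\begin{aligned}dp&=\nu\Lambda^{-2}\sum Q_i^2dW_i+(\nu^2-1)\Lambda^{-3}\sum Q_i^3\,ds,& d(z-sp)&=-s\,dp,\\ d\Pi&=2\nu\Lambda^{-2}\sum Q_i^3dW_i+3(\nu^2-1)\Lambda^{-3}\sum Q_i^4\,ds,& d(\Lambda+s\Pi)&=s\,d\Pi.\end{aligned}\tag{13}$$
For a real label and a smooth $\phi$ with $\phi(0)=0$ and $\phi'(x)=x^2\psi(x)$, equation (10) gives
$$\begin{aligned}d\sum\phi(Q_i)={}&\frac\nu\Lambda\sum Q_i^2\phi'(Q_i)\,dW_i+\frac1{\Lambda^2}\sum\Big[(\nu^2-2)Q_i^3\phi'(Q_i)+\frac{\nu^2}2Q_i^4\phi''(Q_i)\Big]ds\\&+\frac1{\Lambda^2}\sum_{i<j}Q_i^3Q_j^3\,\frac{\psi(Q_i)-\psi(Q_j)}{Q_i-Q_j}\,ds.\end{aligned}\tag{14}$$

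From now on $A$ is a real number, large depending only on $\beta$, and $z$ is the characteristic with label $A$. Put
$$\delta=A^{-1/6}\le\tfrac14,\qquad H=h'(A),\qquad m=(h''(A)/2)^{1/3}.$$
On $[0,\infty)$, the function $h''(u)=2\sum q_i^3(1+q_iu)^{-3}$ decreases and lies between $2(1+u)^{-3}$ and $2$. Hence $H\ge2Am^3$, and
$$\tfrac A2\le h(A)\le A^2,\qquad\tfrac34\le H\le2A,\qquad\tfrac1{1+A}\le m\le1,\qquad m^2/H\le A^{-2/3}.\tag{15}$$

Let $\tau$ be the first time $s\le0$ at which one of
$$p+A,\qquad z-sp-h(A),\qquad\Pi-1,\qquad\Lambda+s\Pi-H,\qquad m^{-3}\sum Q_i^3-1$$
has modulus $\delta$. Set $\tau=\infty$ if there is no such time. By (12), all five processes start from $0$ at $-\infty$. For $s\le\tau\wedge0$,
$$\frac23\le\frac{\Lambda}{H+|s|}\le\frac43,\qquad\|r\|_3\le\frac{2m}\Lambda,\qquad S\le\frac2\Lambda,\qquad|z_s|\le2A(A+|s|).\tag{16}$$
In particular $\Lambda\ge1/2$ and $r_1\le4$. So the characteristic exists and stays to the right of $X_1$ up to that time.

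**Lemma 6.** $\mathbb P(\tau\le0)\le Ce^{-cA^{1/3}}$.

*Proof.* Use (13), and (14) with $\phi(x)=x^3$, for which the double sum vanishes. By (15) and (16), up to $\tau$ each of the five processes has drift rate and bracket rate at most $Cm^2(H+|s|)^{-2}$. So its total drift and bracket are at most $Cm^2/H\le C\delta^4$. Apply the exponential inequality. $\square$

**Proof of Theorem 1(b).** Since $\sum r_i^3\le r_1S$, on $\{\tau=\infty\}$ we have
$$0<z_s-X_1(s)\le\Pi\Lambda^2\Big/\sum Q_i^3\le C_0A^5\qquad(-1\le s\le0),$$
with $C_0$ an absolute constant. As $z_0\ge h(A)-\delta>0$, Lemma 6 gives the lower tail.

Next, let $\hat X$ be obtained by giving the first particle the extra drift $M=C_0A^5+5$ during $[-1,0]$. Lemma 5 gives $\hat X\ge X$. So whenever $\hat X_1<z$, the drift of $\hat X_1$ is at least $M+p-r_1\ge\dot z+M-4$.

Suppose $\tau=\infty$ and $\nu W_1$ oscillates by at most $1$ on $[-1,0]$. This event has probability at least $c$, and on it $\hat X_1(0)\ge z_0-1\ge A/2-2$. By the Cameron–Martin formula and Cauchy–Schwarz,
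$$\mathbb P\big(X_1(0)\ge A/2-2\big)\ge c^2e^{-M^2/\nu^2}.\qquad\square$$

From now on $T=A^{400}$.

**Lemma 7.** With probability at least $1-Ce^{-cA^{1/3}}$, we have $\tau>-T$ and
$$|z_{-T}-h(A)-AT|\le1,\qquad\sup_i\Big|Tr_i(-T)-\frac{q_i}{1+q_iA}\Big|\le CT^{-1/5}.$$

*Proof.* Up to time $(-T)\wedge\tau$, the processes $Tp$, $z-sp$, $T\Pi$ and $\Lambda+s\Pi$ have total drift and bracket at most $C/T$. With the required probability, this gives the first bound and also $|\Lambda_{-T}-H-T|\le1$.

Let $\varepsilon=T^{-1/5}$. For integers $1\le k\le2/\varepsilon$, let $\phi_k$ increase smoothly from $0$ on $[0,k\varepsilon]$ to $1$ on $[(k+1)\varepsilon,\infty)$, with $|\phi_k'|\le C/\varepsilon$ and $|\phi_k''|\le C/\varepsilon^2$. The corresponding $\psi$ has $|\psi'|\le C\varepsilon^{-4}$.

By (14), up to $(-T)\wedge\tau$ the sum $\sum_i\phi_k(Q_i)$ has total drift and bracket at most $C\varepsilon^{-4}/T=C\varepsilon$. So, with the required probability, each of these sums moves by less than $1$.

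Write $q_i^A=q_i/(1+q_iA)$. If $Q_i(-T)\ge(k+1)\varepsilon$, then $\sum_j\phi_k(q_j^A)>i-1$, and so $q_i^A>k\varepsilon$. The same holds with the two sequences exchanged. Thus $|Q_i(-T)-q_i^A|\le2\varepsilon$. Finally, $Tr_i=Q_i(1+O(A/T))$ at time $-T$. $\square$

## 5. Two stability estimates

Let $X=X^q$, with $z$ and $\tau$ as above. We condition on $\mathcal F_{-T}$ and assume $\tau>-T$. Let $Y$ be a system driven by the same $W_i$, started at time $-T$ from an $\mathcal F_{-T}$-measurable configuration to the left of $z_{-T}$. In this section primes refer to $Y$.

**Lemma 8.** Suppose $Y$ has the same constants $t,E$ as $X$. Put $r_i'=(z_s-Y_i)^{-1}$ and $f=\sum_i|r_i-r_i'|$. For $0<\alpha\le1$, with probability at least $1-CTf_{-T}/\alpha$, we have $Y_1<z$ and $f\le C\alpha$ on $[-T,\tau\wedge0]$.

*Proof.* By Lemma 5, both $X$ and $Y$ stay between the systems started from their coordinatewise minimum and maximum. So it suffices to treat the cases $Y\ge X$ and $Y\le X$.

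In these cases $f=\pm(p'-p)$, with both fields evaluated at $z_s$. By (9), the drift of $f$ is
$$S'f\pm(\nu^2-1)\sum(r_i'^3-r_i^3).$$
While $\Lambda f\le1$, (16) gives $r_i,r_i'\le3/\Lambda$ and $S'\le S+6\Lambda^{-2}$. Since $\dot\Lambda=-S\Lambda$, the drift of $\Lambda f$ is then at most $C\Lambda^{-2}\cdot\Lambda f$.

Thus $\Lambda f\exp(-C\int\Lambda^{-2})$, stopped at $\tau$ or when $\Lambda f$ reaches $\alpha$, is a nonnegative supermartingale. Now use the maximal inequality, together with $\int\Lambda^{-2}\le C$, $\Lambda_{-T}\le2T$ and $\Lambda\ge1/2$. $\square$

**Lemma 9.** Let $Y$ have arbitrary constants. Define $r',p',S'$ along its own characteristic $z'$, started from $z'_{-T}=z_{-T}$. Put
$$V=\sum_i(r_i^2-r_i'^2)^2+(S-S')^2+T^{-1}(p-p')^2.$$
There is $C_1=C_1(\beta)\ge6$ such that, with probability at least $1-T^{C_1}V_{-T}$, we have $|z-z'|\le1/T$ and $\sup_i|r_i-r_i'|\le1/T$ on $[-T,\tau\wedge0]$.

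*Proof.* We first show that the drift of $V$ is at most $C(S+S'+T^{-1})V$. Write $D_i=r_i^2-r_i'^2$ and $k(a,b)=2a^2b^3/(a-b)$. By (10),
$$d(r_i^2)=2\nu r_i^3dW_i+\Big[(3\nu^2-4)r_i^4+2Sr_i^2+\sum_{j\ne i}k(r_i,r_j)\Big]ds.$$

*The singular terms.* Fix $i<j$ and a time without collisions. If $j$ is absent from both systems, the pair contributes nothing. Otherwise, move $(a^2,b^2)$ linearly from $(r_i'^2,r_j'^2)$ to $(r_i^2,r_j^2)$ as a parameter $\alpha$ runs over $[0,1]$. We have $a>b>0$ in the interior, and $k$ is continuous along the closed segment.

Write $D_i=ax$ and $D_j=by$, so that $\partial_\alpha a=x/2$ and $\partial_\alpha b=y/2$. Differentiating gives
$$\begin{aligned}D_i\,\partial_\alpha k(a,b)+D_j\,\partial_\alpha k(b,a)&=\frac{a^2b^2}{(a-b)^2}\Big[b(a-2b)x^2+(3a^2-4ab+3b^2)xy+a(b-2a)y^2\Big]\\&=\frac{a^2b^2}4\Big[x^2+18xy+y^2-\frac{\big((3b-a)x-(3a-b)y\big)^2}{(a-b)^2}\Big]\\&\le\tfrac52\big(b^2D_i^2+a^2D_j^2\big).\end{aligned}$$
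Integrate in $\alpha$ and sum over pairs. The singular terms contribute at most $C(S+S')V$ to the drift of $\sum D_i^2$.

*The other terms.* We have
$$\|r^3-r'^3\|_1\le C\sqrt{S+S'}\,\|D\|_2,\qquad\|r^4-r'^4\|_1\le(S+S')\|D\|_2,$$
$$\|Sr^2-S'r'^2\|_2\le S\|D\|_2+S'|S-S'|.$$
With (9) and (11), these bound every remaining term in the drift of $V$, including the Itô corrections, by $C(S+S'+T^{-1})V$.

Stop at $\tau$ or when $V$ reaches $T^{-6}$. Until then $S'\le S+T^{-1}$, so $z'$ continues to exist. Also $\int_{-T}^sS=\log(\Lambda_{-T}/\Lambda_s)\le\log(4T)$. As in Lemma 8, the maximal inequality shows that $V$ reaches $T^{-6}$ with probability at most $T^{C_1}V_{-T}$.

Otherwise $|r_i-r_i'|\le T^{-3/2}$ and $|\dot z-\dot z'|=|p-p'|\le T^{-5/2}$ throughout. $\square$

## 6. Comparing two fields at time $-T$

Put $R=T^{C_1+4}$ and $N=R^5$. Let $q,\tilde q\in\mathcal Q_0$ satisfy $\|q-\tilde q\|_\infty\le N^{-20}$. Tildes refer to $X^{\tilde q}$. Let $\mathcal E\in\mathcal F_{-T}$ be the event that the conclusion of Lemma 7 holds for both systems. Put $\Delta=\mathcal G_{-T}-\tilde{\mathcal G}_{-T}$.

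The $x$-derivative of $x^4u^3/(1+xu)$ is $x^3u^3[3(1+xu)^{-1}+(1+xu)^{-2}]$. For $u\in\mathbb H$ and real $x$, we have $|1+xu|\ge\operatorname{Im}u/|u|$. Hence
$$|h(u)-\tilde h(u)|\le\frac{8|u|^5}{N^{20}(\operatorname{Im}u)^2}\quad(u\in\mathbb H),\qquad|h(A)-\tilde h(A)|\le\frac{8A^3}{N^{20}}.\tag{17}$$

**Lemma 10.** For $1\le\rho\le6R$,
$$\mathbb E\Big[1_{\mathcal E}\iint_{|\zeta|\le\rho}|\Delta(\zeta)|\,d^2\zeta\Big]\le C\rho(\log T)^3 .$$

*Proof.* Let $\ell=(\log T)^2$. Fix $\zeta$ with $|\operatorname{Re}\zeta|\le N$ and $\eta=\operatorname{Im}\zeta\in[1/N,N]$.

*Step 1: the label.* By (3) and subordination at time $\vartheta(-T)$, there is $u\in\mathbb H$, continuous in $\zeta$, such that
$$\zeta=h(u)+Tu=u\Big(T+\sum\frac{q_i^3u}{1+q_iu}\Big).$$
Put $v=\operatorname{Im}u$. Each term of the sum has argument in $(0,\arg u)$. Hence $\frac12\arg\zeta<\arg u<\arg\zeta$, and the factor in parentheses has modulus at least $T\sin\arg\zeta$. So $|u|\le|\zeta|^2/(T\eta)\le N^3$.

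If $\eta=N$, then $\arg u\in(\pi/8,3\pi/4)$, so $|1+q_iu|\ge1/3$ and $N\le T|u|+3|u|^2$. In that case $|u|\ge1$ and $v\ge1/3$.

*Step 2: the case $\eta v\ge2\ell$.* Here $1/N\le v\le N^3$. Take either system. Let $Z_s$ be its characteristic with label $u$, and let $z$ and $\tau$ refer to its characteristic with label $A$. Put
$$P_s=\dot Z_s,\qquad e_s=Z_s-(s+T)P_s-\zeta,\qquad\text{so that}\quad de=-(s+T)\,dP .$$
By (12) and (17), $P_{-\infty}=-u$ and $|e_{-\infty}|\le1/v$.

Stop at $(-T)\wedge\tau$, or earlier if $|P+u|=\ell/\eta$ or $|e|=\ell/v$. Put $\eta_s=\eta+|s+T|v$. Before stopping,
$$\big|Z_s-\zeta-|s+T|u\big|\le\frac\ell v+\frac{|s+T|\ell}\eta=\frac{\ell\,\eta_s}{\eta v}\le\frac{\eta_s}2 .$$
So $\operatorname{Im}Z_s\ge\eta_s/2$, and $\sum|Z_s-X_i|^{-2}\le|\operatorname{Im}P_s|/\operatorname{Im}Z_s\le4v/\eta_s$. Therefore
$$\sum_i|Z_s-X_i|^{-k}\le Cv\,\eta_s^{1-k}\qquad(k=3,4).$$

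By (9) and $d\eta_s=-v\,ds$, the process $P$ has total drift at most $C/\eta$ and bracket at most $C/\eta^2$. Since $|s+T|\le\eta_s/v$, on $[-N^{22},-T]$ the process $e$ has total drift at most $Cv^{-1}\log N$ and bracket at most $Cv^{-2}\log N$.

For $s\le-N^{22}$ we use the real characteristic instead. By (16),
$$\frac{z_s-X_i}{|Z_s-X_i|}\le1+\frac{|z_s-Z_s|}{\operatorname{Im}Z_s}\le CN^4,\qquad\text{so}\qquad\Big(\sum|Z_s-X_i|^{-3}\Big)^{1/3}\le\frac{CN^4}{|s|}.$$
These times add at most $CN^{-10}\le C/v$ to the total drift of $e$, and at most $CN^{-6}\le C/v^2$ to its bracket.

By the exponential inequality, the two extra stopping conditions occur with probability at most $Ce^{-c(\log T)^3}$. Otherwise, on $\mathcal E$,
$$|Z_{-T}-\zeta|\le\ell/v\le\eta/2,\qquad|\mathcal G_{-T}(Z_{-T})+u|\le\ell/\eta .$$
The function $-\operatorname{Im}\mathcal G_{-T}$ is positive and harmonic on $\mathbb H$. By Harnack's inequality it is at most $Cv$ on the disc $|w-\zeta|\le\eta/2$. Since $|\mathcal G'(w)|\le|\operatorname{Im}\mathcal G(w)|/\operatorname{Im}w$, we obtain
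$$|\mathcal G_{-T}(\zeta)+u|\le C\ell/\eta .$$
This holds for both systems with the same $u$, so $|\Delta(\zeta)|\le C\ell/\eta$.

*Step 3: the case $\eta v<2\ell$.* By Step 1 and continuity, there is a point $\zeta_1$ directly above $\zeta$, at height $\eta_1\le N$, with $\eta_1v_1=2\ell$. Apply Step 2 there. It gives $|\Delta(\zeta_1)|\le C\ell/\eta_1$, and $\eta_1|\operatorname{Im}\mathcal G_{-T}(\zeta_1)|\le C\ell$ for both systems.

The quantity $\operatorname{Im}w\,|\operatorname{Im}\mathcal G(w)|$ increases with the height of $w$. So $|\mathcal G_{-T}'(w)|\le C\ell/(\operatorname{Im}w)^2$ on the segment from $\zeta$ to $\zeta_1$. Integrating gives $|\Delta(\zeta)|\le C\ell/\eta$ again, with the same exceptional probability.

*Step 4: integration.* For either system, with $o=z_{-T}$,
$$\mathcal G_{-T}(\zeta)=p-S(\zeta-o)+(\zeta-o)^2\sum\frac{r_i^2}{\zeta-X_i}.$$
On $\mathcal E$ we have $\sum r_i^2\le1$. For $|\zeta|\le6R$, the field is therefore at most $CR+CR^2\sum r_i^2|\zeta-X_i|^{-1}$ in modulus.

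If $|\operatorname{Im}\zeta|\ge1/N$, this is at most $CN^2$. The exceptional events of Steps 2 and 3 are then negligible, and by conjugation symmetry $\mathbb E[1_{\mathcal E}|\Delta(\zeta)|]\le C\ell/|\operatorname{Im}\zeta|$. This region contributes at most $C\rho\ell\log N$.

On the strip $|\operatorname{Im}\zeta|<1/N$, use $|\zeta-X_i|^{-1}\le|\operatorname{Re}\zeta-X_i|^{-1/2}|\operatorname{Im}\zeta|^{-1/2}$. The strip contributes at most $CR^2\sqrt{R/N}=C$. $\square$

## 7. Proof of Theorem 2

Keep the setting of Section 6 and work on $\mathcal E$ at time $-T$. Put $o=z_{-T}$ and $R_0=T^{21/20}$, so that $|o|\le R_0$. By Lemma 7 and (17), $|o-\tilde z_{-T}|\le3$. By (16), all particles of both systems lie at least $cT$ to the left of both points.

Define
$$J(\rho)=\frac1{2\pi}\oint_{|\zeta-o|=\rho}|\Delta(\zeta)|\,|d\zeta| .$$
Lemma 10 gives $\mathbb E[1_{\mathcal E}\int_\rho^{2\rho}J]\le C\rho(\log T)^3$ for $R_0\le\rho\le2R$. So there is a deterministic $\rho_*\in[R,2R]$ such that $\mathbb E[1_{\mathcal E}J(\rho_*)]\le C(\log T)^3$ and almost surely no particle lies on that circle. By a dyadic sum and Markov's inequality, outside an event of probability $C/A$,
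$$J(\rho_*)\le T,\qquad\int_{R_0}^{\rho_*}\frac{J(\rho)}{\rho^2}\,d\rho\le T^{-1-1/40}.\tag{18}$$

Let $Y$ be the system with the constants of $\tilde X$, started at time $-T$ from the particles of $X$ above $o-\rho_*$ and the particles of $\tilde X$ below $o-\rho_*$.

*$Y$ stays close to $X$.* At time $-T$, the function $\mathcal G-\mathcal G^Y$ is holomorphic in the disc $|w-o|\le\rho_*$. The function $\mathcal G^Y-\tilde{\mathcal G}$ is holomorphic outside the disc and vanishes at infinity. Hence, inside the disc,
$$(\mathcal G-\mathcal G^Y)(w)=\frac1{2\pi i}\oint_{|\zeta-o|=\rho_*}\frac{\Delta(\zeta)}{\zeta-w}\,d\zeta .$$
In the notation of Lemma 9, this gives $|p-p'|\le T/R$ and $|S-S'|\le T/R^2$.

The sequences $r$ and $r'$ differ only where both are at most $1/R$. So $\sum(r_i^2-r_i'^2)^2\le(S+S')/R^2$, and $V_{-T}\le CT^2/R^2$. Thus the conclusion of Lemma 9 fails with probability at most $C/T$.

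*$Y$ stays close to $\tilde X$.* Let $n_Y(\rho)=\#\{i:o-Y_i<\rho\}$ at time $-T$, and define $n_X$ and $n_{\tilde X}$ likewise. Since the sequences are ordered,
$$\sum_i\Big|\frac1{o-Y_i}-\frac1{o-\tilde X_i}\Big|=\int_0^\infty\frac{|n_Y(\rho)-n_{\tilde X}(\rho)|}{\rho^2}\,d\rho.\tag{19}$$
For almost every $\rho\le\rho_*$, the numerator equals $|n_X-n_{\tilde X}|$, which is at most $J(\rho)$ by the residue theorem. For $\rho\ge\rho_*$ it is constant and at most $J(\rho_*)$. By (18), the range $\rho\ge R_0$ contributes at most $T^{-1-1/40}+T/R$.

The range $\rho\le R_0$ contributes
$$\sum_i\Big|\frac1{o-X_i}\vee\frac1{R_0}-\frac1{o-\tilde X_i}\vee\frac1{R_0}\Big| .$$
By the $\ell^3$ bound in (16), at most $C(R_0/T)^3=CT^{3/20}$ terms are nonzero. By Lemma 7, each is at most $CT^{-6/5}$.

So (19) is at most $CT^{-1-1/40}=CT^{-1}A^{-10}$. Replacing $o$ by $\tilde z_{-T}$ changes each term on its left side by a bounded factor. Apply Lemma 8 to $\tilde X$ and $Y$ with $\alpha=A^{-5}$. Its conclusion fails with probability at most $CA^{-5}$.

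*The Hölder bound.* By Lemma 6 we may also assume $\tau=\tilde\tau=\infty$. On $[-A,0]$, the three characteristics $z,z',\tilde z$ are then $O(A^2)$. The map $(z,r)\mapsto(z-1/r)\vee(-A)$ is $1$-Lipschitz in $z$ and $(|z|+A)^2$-Lipschitz in $r\ge0$. Combining the two comparisons, with probability at least $1-C/A$,
$$\sup_i\sup_{s\in[-A,0]}\big|X_i(s)\vee(-A)-\tilde X_i(s)\vee(-A)\big|\le CA^4\cdot A^{-5}.$$

Hence $\mathbb E\,d(X^q,X^{\tilde q})\le C/A$ whenever $\|q-\tilde q\|_\infty\le N^{-20}$. Since $N$ is a fixed power of $A$ and $d\le1$, this is the Hölder bound on $\mathcal Q_0$. By completeness, $q\mapsto X^q$ extends uniquely to $\mathcal Q$ with the same bound.

*Identification of $X^0$.* Take $q_1=\dots=q_n=n^{-1/3}$, so that $t=n^{1/3}$ and $E=-a_i=n^{2/3}$. Then $\lambda_i(\vartheta)+n^{2/3}=\sqrt\vartheta\,\mu_i(\log(\vartheta/t))$, with $\mu$ the stationary process of Section 2. With $b=1-s/t$, formula (7) becomes
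$$X_i^q(s)=\sqrt b\,\big(n^{1/6}\mu_i(-\log b)-2n^{2/3}\big)-n^{2/3}(\sqrt b-1)^2 .$$
As $n\to\infty$, this converges in law to $\mathcal A_i(s)-s^2/4$.

The description of the limit laws follows from the compactness of $\mathcal Q$ and the density of $\mathcal Q_0$. The Lévy bound follows by taking $\tilde q=0$, with Theorem 1(b) removing the truncation in $d$. $\square$

## 8. Proof of Theorem 3

The implication 3 ⇒ 2 is immediate.

**1 ⇒ 3.** In the normalisation (3), $t\ge1/q_1\to\infty$ and $h(u)\to u^2$ locally uniformly. With $b=1+s/t$, formulas (7) and (3) give
$$\lambda_i(t+s)-bE=b\,X_i^q(s/b)\quad(-t<s\le0),\qquad E_{t+s}-bE=\min_u\big(b\,h(u)-su\big).$$
By convexity, the minimum tends to $-s^2/4$ and the minimiser $u_s$ tends to $s/2$, locally uniformly in $s\in\mathbb R$. Theorem 2 now gives the convergence in statement 3 on $(-\infty,0]$.

For fixed $M>0$, replacing $t$ by $t+M$ multiplies $\sigma_tq_i$ by $(1+M/t)/(1+q_iu_M)$. This factor tends to $1$ uniformly in $i$. So $\sigma_{t+M}\to1$, and statement 1 also holds at time $t+M$. Applying the one-sided result there, and using the stationarity of $\mathcal A$, gives convergence on $(-\infty,M]$.

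**2 ⇒ 1.** Let $q\in\mathcal Q$ be any limit point of the parameters. By Theorem 2, $X^q(0)$ and $X^0(0)$ have the same law. We must show that $q=0$.

Put $\kappa=1-\sum q_i^3$. Then
$$h_q''(u)=2\kappa+2\sum q_i^3(1+q_iu)^{-3}\longrightarrow2\kappa\qquad(u\to\infty).$$
For fixed $u\ge0$, the values $h_q(u)$, $h_q'(u)$ and $h_q''(u)$ are continuous in $q\in\mathcal Q$. This follows from the definition of $h_q$ and the bound $q_i\le i^{-1/3}$.

Suppose $\kappa=0$. Then $h_q(u)=o(u^2)$, so $I^+(x)=\int_0^\infty(x-h_q)_+\,du$ satisfies $I^+(x)/x^{3/2}\to\infty$. Theorem 1(a) and Fatou's lemma give $\mathbb P(TW_\beta>x)\le Ce^{-\theta I^+(x)/2}$. This contradicts the right tail of $TW_\beta$. So $\kappa>0$.

For parameters in $\mathcal Q_0$, Lemma 6 and (16) show that, with probability at least $1-Ce^{-cA^{1/3}}$,
$$h(A)-X_i(0)\ge c\sqrt i\ \text{ for all }i,\qquad\sum_i\big(h(A)-X_i(0)\big)^{-3}=\big(1+O(A^{-1/6})\big)\frac{h''(A)}{2h'(A)^3}.$$
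Indeed, at time $0$ we have $ir_i^2\le S\le4$, $|z_0-h(A)|\le\delta$, and $\sum r_i^3=\Lambda^{-3}\sum Q_i^3$.

The first bound dominates the series uniformly. So both statements pass to limits and hold for all parameters in $\mathcal Q$.

As $A\to\infty$, we have $h_q(A)\sim\kappa A^2$ and $h_q'(A)\sim2\kappa A$. Therefore
$$x^{3/2}\sum_i\big(x-X_i^q(0)\big)^{-3}\longrightarrow\frac1{8\sqrt\kappa}\quad\text{in probability as }x\to\infty .$$
For $X^0(0)$ the same limit equals $1/8$. Hence $\kappa=1$, that is, $q=0$. $\square$
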